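\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb}
\usepackage[height=23cm,width=16.5cm,centering]{geometry}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\out}{out}
\DeclareMathOperator{\inn}{in}
\newcommand{\gL}{\Lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\hB}{\widehat{B}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\alph{enumi}}

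\begin{document}

\title{Morita equivalence classification of the tame symmetric algebras of period four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, by quivers and relations, the representation-infinite tame symmetric algebras of period four over an algebraically closed field of any characteristic. Apart from Erdmann's algebras of quaternion type, they are the algebras of weighted triangulations of closed orbifolds, as predicted by Skowro\'nski. With at least four simple modules, it suffices to assume that the simple modules have period four. The proof brings an algebra to a standard form by good mutations and then carries the relations back.
\end{abstract}

\maketitle

\section*{Introduction}

Blocks of group algebras with generalized quaternion defect groups are tame and symmetric, and their non-projective indecomposable modules have period dividing four. Erdmann~\cite{E} classified the algebras with these properties whose Cartan matrix is non-singular. They have at most three simple modules. Without the condition on the Cartan matrix there are many more examples, constructed from triangulated surfaces by Ladkani~\cite{La} and by Erdmann and Skowro\'nski~\cite{ES1}, who called them weighted surface algebras.

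A representation-infinite tame symmetric algebra whose simple modules have period four is said to be of \emph{generalized quaternion type}. Such algebras were classified in~\cite{ES3} under the assumption that the quiver is $2$-regular. They are then socle deformations of weighted surface algebras, or belong to the exceptional family of higher tetrahedral algebras~\cite{ES2}. Examples with other quivers were constructed in \cite{ES4,BEHSY,HSS,SS}. Skowro\'nski conjectured that the largest of these families is closed under mutation, contains all the algebras derived equivalent to weighted surface algebras, and perhaps contains all the tame symmetric algebras of period four, see \cite[Section~1]{SS} and~\cite{Sk}. Beyond the $2$-regular case, the results towards the last assertion which we know of describe parts of the quiver: the vertices with one incoming and one outgoing arrow in a biregular quiver~\cite{EHS2}, and the position of the $2$-cycles~\cite{Sk}.

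In the present paper we determine both the quiver and the relations, with no assumption on the quiver. We define one family of algebras $\gL(T,w)$, given by the relations of weighted surface algebras with arbitrary positive weights. Theorem~\ref{t:main} says that, with at least four simple modules, these are exactly the algebras of generalized quaternion type. The higher tetrahedral algebras turn out to be members of the family. Theorem~\ref{t:small} reduces the periodic algebras with fewer simple modules to the known lists. It also follows that, with at least four simple modules, an algebra of generalized quaternion type is periodic. For general algebras, simple modules of period four do not force periodicity~\cite{En}.

We follow the bottom-up method which Bastian, Holm and Ladkani~\cite{BHL} applied to cluster-tilted algebras of type $D$. A combinatorial mutation is \emph{good} if it is realized by a tilting mutation of the algebra. One finds the good mutations by a local analysis, and uses them to reach a standard form. In our situation the combinatorial objects are not given in advance, and the good mutations serve to find them. We attach to the algebra an exchange matrix all of whose mutations are good, up to a symmetry. Tameness makes this matrix mutation-finite, so the classification of Felikson, Shapiro and Tumarkin provides an orbifold. We then show that flips are good on the level of relations.

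Several ideas come from other work. The link between tameness and finite mutation type is due to Geiss, Labardini-Fragoso and Schr\"oer~\cite{GLS}, for non-degenerate potentials. Our description of the $2$-cycles overlaps with~\cite{Sk}, and the counting arguments and wild trees used for it are in the spirit of \cite{EHS1,EHS2,ES3}. Mutations of relations were computed, in other generalities, in \cite{BIRS,LF,La,HSS,SS}. Lemma~\ref{l:swap} is an analogue of Labardini-Fragoso's theorem on popped potentials~\cite{LF}.

Section~\ref{s:prelim} contains preliminaries and Section~\ref{s:main} the main results. In Section~\ref{s:good} we construct the exchange matrix and determine its good mutations. Section~\ref{s:flips} deals with mutations of the algebras $\gL(T,w)$. In Section~\ref{s:std} we find standard forms and prove Theorem~\ref{t:main}. The appendix contains the proof of Theorem~\ref{t:small}.

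\section{Preliminaries}\label{s:prelim}

\subsection{Algebras of generalized quaternion type}

We work over an algebraically closed field $K$, use right modules and compose paths from left to right. A finite-dimensional algebra $A$ is a \emph{GQT algebra} if it is connected, symmetric, tame and representation-infinite, and $\Omega^4S\simeq S$ for every simple module $S$. The last condition holds if $A$ is \emph{periodic of period four}, that is, has $\Omega$-period four as a bimodule.

Let $A=KQ/I$ be a basic GQT algebra with $n$ vertices, and let $J\subset KQ$ be the arrow ideal. Write $a_{ij}$ for the number of arrows $i\to j$, and put $b_{ij}=a_{ij}-a_{ji}$. Let $\out(i)$ and $\inn(i)$ be the numbers of arrows starting and ending at $i$. A \emph{neighbor} of $i$ is another vertex joined to $i$ by an arrow, and a \emph{leaf} is a vertex with exactly one neighbor. We write $y\Rightarrow x$ for a double arrow.

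Let $p_i$ be the dimension vector of $P_i=e_iA$, and put
\[
v_i=\dim P_i,\qquad d_i=\dim A/A(1-e_i)A .
\]
Thus $d_i=1$ if and only if there is no loop at $i$. Since $\Omega^2S_i\simeq\Omega^{-2}S_i$, there is an exact sequence
\begin{equation}\label{e:seq}
0\to S_i\to P_i\to P_i^-\to P_i^+\to P_i\to S_i\to0,\qquad
P_i^-=\bigoplus_{j\to i}P_j,\quad P_i^+=\bigoplus_{i\to j}P_j .
\end{equation}
Any choice of the arrows and the minimal relations starting at $i$ gives the maps $P_i^-\to P_i^+\to P_i$. The components of $P_i\to P_i^-$ are then a possible choice of the arrows ending at $i$. The dual statement also holds.

\begin{lemma}\label{l:num}
\begin{enumerate}
\item The space $e_i(I/(IJ+JI))e_j$ has dimension $a_{ji}$. Hence any $|Q_1|$ elements of $I$ which are independent modulo $IJ+JI$ generate $I$ modulo every power of $J$.
\item We have $\sum_ja_{ij}p_j=\sum_ja_{ji}p_j$. We call this the \emph{balance} at $i$.
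\item We have $\dim P_i^+=\dim P_i^->v_i$. In particular, if $p_x=p_y$, then either $y\Rightarrow x$ or there is an arrow $z\to x$ with $z\neq y$.
\end{enumerate}
\end{lemma}
\begin{proof}
The space in (a) is dual to $\Ext^2(S_i,S_j)$, so (a) and (b) follow from~\eqref{e:seq}. If (c) fails, then $\Omega^2S_i$ is a simple module $S_j$. Then $P_i^\pm=P_j$ and $P_j^\pm=P_i$, so $A$ is a Nakayama algebra and is representation-finite.
\end{proof}

\subsection{Free paths and wild trees}

The \emph{separated graph} of $Q$ has vertices $i^+,i^-$ and an edge between $i^+$ and $j^-$ for every arrow $i\to j$. Since $KQ/J^2$ is tame, any Euclidean subgraph of it is a whole component. Hence $a_{ij}\le2$, with equality only if $\out(i)=\inn(j)=2$. If $n\ge2$, there is at most one loop at each vertex.

A path is \emph{free} if it occurs with non-zero coefficient in no element of $I$. A \emph{free tree} is a finite oriented tree with a map to $Q$ which takes paths to free paths, and is injective on the arrows starting at any vertex and on those ending at any vertex. We write $Y(r,s,t)$ for the star whose three arms have $r$, $s$ and $t$ edges. Recall that $Y(2,2,2)$ and $Y(1,3,3)$ are Euclidean.

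\begin{lemma}\label{l:free}
\begin{enumerate}
\item A path from $i$ to $j$ whose proper subpaths are free occurs in no element of $IJ+JI$. It is therefore free if $a_{ji}=0$.
\item Let $y\Rightarrow x\to c$ with $a_{cy}\le1$. After a linear change of the two arrows $y\to x$, one of them forms a free path with $x\to c$. The dual statement holds for $c'\to y\Rightarrow x$, and both can be arranged at once.
\item No free tree properly contains a Euclidean tree.
\item If $i\ne j$ and $a_{ij},a_{ji}>0$, then $a_{ij}=a_{ji}=1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) follows from Lemma~\ref{l:num}(a). In (b), the coefficients of the two paths $y\to x\to c$ in elements of $I$ span at most a line in the plane of arrows. Any two lines lie on coordinate axes of a suitable basis.

The non-free paths span an ideal containing $I$, and the quotient by it is a tame monomial algebra. A free tree is a convex subcategory without relations of the universal Galois covering of this quotient. The covering is tame by \cite[Proposition~2]{DS}, which gives (c).

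If $a_{ij}=2$ in (d), there is no loop at $j$, so both paths $j\to i\to j$ are free. Attaching $j\to i$ to the middle of a long zigzag along the double arrow contradicts (c).
\end{proof}

We call a tree \emph{forbidden} if it contradicts (c). Unless another reason is given, the paths in the trees below are free by (a).

\subsection{Mutations of algebras}

Let $A$ be symmetric, let $k$ be a vertex and put $e=1-e_k$. Let $Z_k=(P\to P_k)$ be a minimal right $\add(eA)$-approximation, placed in degrees $0$ and $1$. Then $eA\oplus Z_k$ is a tilting complex, whose endomorphism algebra $\mu_k^+(A)$ is the \emph{positive mutation} of $A$ at $k$. The negative mutation $\mu_k^-$ is defined dually and is inverse to $\mu_k^+$, see~\cite{AI}. Mutations are positive unless stated otherwise.

An algebra derived equivalent to a symmetric algebra $A$ is symmetric and has the same representation type. It is periodic of period four if $A$ is. See \cite[Section~2]{SS} for these facts and their sources.

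\subsection{Triangulations}\label{s:tri}

An \emph{orbifold} is a compact connected oriented surface with a finite non-empty set of marked points, at least one on each boundary component, and a finite set of interior orbifold points. Interior marked points are \emph{punctures}. A \emph{triangulation} $T$ cuts the orbifold, by arcs between marked points, into triangles and one monogon around each orbifold point. The arc bounding a monogon is \emph{pending}. A self-folded triangle consists of a \emph{radius} and of a \emph{rim} enclosing it.

The quiver $Q(T)$ has the arcs as vertices. It has one arrow, following the orientation, for each corner of a triangle or monogon whose two sides are arcs. Let $\pi$ take each radius to its rim and fix the other arcs. Let $b^T_{xy}$ be the number of arrows $\pi x\to\pi y$ minus the number of arrows $\pi y\to\pi x$. Put $d^T_x=2$ if $x$ is pending and $d_x^T=1$ otherwise. The exchange matrix of $T$ is $\hB(T)=(b^T_{xy}d^T_y)$.

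Every arc other than a radius can be flipped, and a flip changes $\hB(T)$ by Fomin--Zelevinsky mutation. The triangulations containing a given set of arcs are connected by flips of the other arcs \cite{FoST,FST3}. The \emph{diagram} of a skew-symmetrizable matrix $(m_{xy})$ has an arrow $x\to y$ of weight $|m_{xy}m_{yx}|$ whenever $m_{xy}>0$.

\begin{theorem}[\cite{FST1,FST2,FST3}]\label{t:FST}
A connected mutation-finite diagram with at least three vertices is the diagram of a triangulated orbifold, or is mutation equivalent to one of
\[
E_r,\ \widetilde E_r,\ E_r^{(1,1)}\ (r=6,7,8),\quad X_6,\ X_7,\quad F_4,\ \widetilde F_4,\ F_4^{(*,+)},\ F_4^{(*,*)},\quad \widetilde G_2,\ G_2^{(*,+)},\ G_2^{(*,*)}.
\]
\end{theorem}

The last three diagrams have an arrow of weight $3$. All the others except $X_7$ have a vertex of valency one. The diagram $X_7$ consists of three triangles $c\to x_r\Rightarrow y_r\to c$ with a common vertex $c$.

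\begin{lemma}\label{l:kernel}
Suppose $\sum_yb^T_{xy}\xi_y=0$ for all $x$. Put $u_x=\sum_{\pi y=x}\xi_y$ for every arc $x$ other than a radius, and $u_x=0$ for every boundary segment $x$. There is a function $\phi$ on the marked points such that $u_x=\phi(p)+\phi(q)$, where $p$ and $q$ are the ends of $x$.
\end{lemma}
\begin{proof}
In each triangle which is not self-folded, there are unique values at the corners whose sums along the sides are the $u_x$. If $x$ lies in two such triangles, the equation for $x$ says that the difference of the values at its ends is the same in both. If $x$ lies in only one, it says that this difference is zero. Hence all the values around a marked point agree.
\end{proof}

A triangulation of a closed orbifold of genus $g$, with $p$ punctures and $o$ orbifold points, has $6g-6+3p+2o$ arcs. Let $\cO_5$ be the sphere with $p=3$ and $o=1$. Let $T_5$ be its triangulation in which the triangle on the pending arc has as its other sides the two sides of a digon containing a puncture of valency two.

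Every closed orbifold with at least four arcs has a \emph{standard triangulation}, obtained by repeatedly inserting punctures of valency three into triangles of an initial one. If $g>0$ or $o\ge3$, we start with a triangulation having one puncture. For the sphere with $o=0$ we start with the tetrahedron. For $o=1$ we start with $T_5$, and make the first insertion next to the puncture of valency two. For $o=2$ we start with an annulus of two triangles bounded by two pending arcs. In a standard triangulation other than $T_5$, all valencies are at least three.

\section{Main results}\label{s:main}

\subsection{The algebras of weighted triangulations}

Let $T$ be a triangulation of a closed orbifold, with at least four arcs. The quiver $Q(T)$ is \emph{$2$-regular}: two arrows start and two end at each vertex. An arrow $\theta$ is followed by the arrow $f(\theta)$ in the same triangle or monogon, and by the arrow $g(\theta)$ at the same puncture. A \emph{$g$-path} is a path $\theta g(\theta)g^2(\theta)\cdots$.

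\begin{dfn}
A \emph{weighting} $w$ consists of an integer $m_p\ge1$ and a scalar $c_p\in K^\times$ for each puncture $p$, and a scalar $h\in K$ for each orbifold point. It is \emph{singular} if the orbifold is a sphere with four punctures and no orbifold points, all $m_p=1$, and $\prod_pc_p=1$.

For an arrow $\theta$ at a puncture $p$ of valency $n_p$, define $C_\theta$ by requiring that $\theta C_\theta$ be the $g$-path of length $m_pn_p$. Put $h_\theta=h$ if $\theta$ is the loop of a monogon with scalar $h$, and $h_\theta=0$ otherwise. Let $F(T,w)$ be the quotient of $KQ(T)$ by the relations
\begin{equation}\label{e:rel}
f(\theta)f^2(\theta)=c_p\,C_\theta\,(1+h_\theta\theta),\qquad \theta\text{ an arrow}.
\end{equation}
A self-folded triangle is \emph{split} if its inner puncture has $m_p=1$. Its two arrows between the radius and the rim are then called \emph{split arrows}. Let $L$ be the ideal generated by all the other arrows, and put
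\[
\gL(T,w)=\varprojlim_r F(T,w)/L^r .
\]
\end{dfn}

\begin{remark}\label{r:split}
In the presence of split triangles $\gL(T,w)$ is not basic, but its basic algebra is easily read off. Consider a self-folded triangle with rim $\ell$ based at $p$, radius $k$ and inner puncture $q$. Its arrows are $\sigma\colon\ell\to k$, $\tau\colon k\to\ell$ and a loop $\eta$ at $k$. Put $\eps=\sigma\tau$ and $C_\sigma=\tau X$. Its relations are
\begin{equation}\label{e:fold}
\tau\sigma=c_q\eta^{m_q-1},\qquad \eta\tau=c_p\tau X,\qquad \sigma\eta=c_pX\sigma .
\end{equation}
By the relations of the other triangle at $\ell$, both $c_p\eps X$ and $c_pX\eps$ equal the cycle around that triangle. Hence $\eps X=X\eps$.

If $m_q=1$, the last two relations in~\eqref{e:fold} therefore only say that $c_q\eta=c_p\tau X\sigma$, and the first says that $\sigma,\tau$ split the idempotent $\eps/c_q$. Up to Morita equivalence, we may thus replace the triangle by a loop $\eps$ at $\ell$ with the single relation $\eps^2=c_q\eps$. We label the idempotents $\eps/c_q$ and $e_\ell-\eps/c_q$ by $k$ and $\ell$. In this way the vertices of the basic algebra are always the arcs of $T$.

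For the same reason, the loop $\theta$ of a monogon commutes with $C_\theta$. Hence reversing the orientation gives the opposite algebra.
\end{remark}

The relations~\eqref{e:rel} are those of \cite{ES1,ES4,BEHSY}. The substitution in Remark~\ref{r:split} produces, up to signs, those of the blocks of types IV and V in~\cite{SS}. These papers add lists of zero relations where we complete. We write $W(T,w)$ for the socle deformed weighted surface algebra defined in this way when $m_pn_p\ge2$ for all $p$. Its quiver is $Q(T)$ without the arrows with $m_pn_p=2$. We need the following results.

\begin{theorem}\label{t:ES}
\begin{enumerate}
\item \cite{ES1,ES4,BEHSY} Let $w$ be non-singular. Suppose that $m_pn_p\ge3$ for all $p$, or that $T=T_5$. Then $W(T,w)$ is a GQT algebra and is periodic of period four.
\item \cite[Main Theorem]{ES3}, \cite[Theorem~1.4]{ES1} A basic GQT algebra whose quiver is $2$-regular with at least three vertices is either a non-singular socle deformed weighted surface algebra with all $m_pn_p\ge3$, or a higher tetrahedral algebra $\gL(m,\la)$ with $m\ge2$ and $\la\in K^\times$.
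\item \cite{ES2} The algebra $\gL(m,\la)$ has dimension $36m$. Up to rescaling of the arrows, it does not depend on $\la\in K^\times$.
\end{enumerate}
\end{theorem}

\subsection{The classification}

\begin{theorem}\label{t:main}
For a connected finite-dimensional algebra $A$ with at least four simple modules, the following conditions are equivalent:
\begin{enumerate}
\item $A$ is of generalized quaternion type;
\item $A$ is symmetric, tame, representation-infinite and periodic of period four;
\item $A$ is Morita equivalent to $\gL(T,w)$, for a triangulation $T$ of a closed orbifold and a non-singular weighting $w$.
\end{enumerate}
Every algebra $\gL(T,w)$ with $w$ non-singular is finite-dimensional and satisfies these conditions.
\end{theorem}

\begin{theorem}\label{t:small}
A GQT algebra with at most three simple modules has a positive definite Cartan matrix, or a $2$-regular quiver with three vertices. Hence, if it is periodic of period four, it is an algebra of quaternion type as classified in~\cite{E}, or a socle deformed weighted surface algebra.
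\end{theorem}

Condition (b) of Theorem~\ref{t:main} is invariant under derived equivalence, so we obtain the following.

\begin{cor}
Up to Morita equivalence, the class of algebras $\gL(T,w)$ with $w$ non-singular is closed under derived equivalence, and in particular under all mutations.
\end{cor}

\begin{remark}
These statements establish the three parts of Skowro\'nski's conjecture for the family defined by completion. One configuration which is not among the blocks of~\cite{SS} has to be included, namely a triangle surrounded by three split triangles. It yields the higher tetrahedral algebras, see Lemma~\ref{l:higher}. We do not determine when two of the algebras $\gL(T,w)$ are isomorphic.
\end{remark}

\section{Good mutations}\label{s:good}

In this section $A=KQ/I$ is a basic GQT algebra with $n\ge2$ vertices. Primes refer to a mutation of $A$, and ``dually'' refers to passing to $A^{op}$.

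\subsection{The quiver of a mutation}

By \cite[Theorem~1.4]{GSS} and its proof, the fourth bimodule syzygy of $A$ is a twist $A_\psi$ of $A$ by an automorphism. Let $\bP$ be the complex formed by the first four terms of the minimal bimodule resolution. For a module $X$, the complex of projectives $X\otimes_A\bP$ has cohomology $X$ in degree $0$ and $X_\psi$ in degree $-3$. In particular $\psi$ fixes the simple modules. The class of $X\otimes_A\bP$ in the Grothendieck group of projectives is additive in $X$, so by~\eqref{e:seq}
\begin{equation}\label{e:class}
[X\otimes_A\bP]=-\sum_{i,j}\dim(Xe_i)\,b_{ij}\,[P_j].
\end{equation}

\begin{prop}\label{p:mut}
The algebra $A'=\mu_k^+(A)$ is a GQT algebra. If $k$ has no loop, or lies on no $2$-cycle, then for $i,j\ne k$:
\begin{enumerate}
\item $a'_{jk}=a_{kj}$, $a'_{kj}=a_{jk}$ and $b'_{ij}=b_{ij}+d_k(a_{ik}a_{kj}-a_{jk}a_{ki})$;
\item $a'_{ij}=a_{ij}$ and $a'_{ji}=a_{ji}$ if $i$ is not a neighbor of $k$;
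\item $d'_k=d_k$, and $d'_j=d_j$ unless $j$ and $k$ form a $2$-cycle.
\end{enumerate}
\end{prop}
\begin{proof}
For $j\ne k$, let $X_j=\Hom_{eAe}(Ae,S_je)$. This is the largest submodule of $P_j$ whose quotient by the socle has only composition factors $S_k$. Put $X_k=S_k[-1]$. Multiplying the approximation $P\to P_k$ by $e$ gives a projective cover over $eAe$. Hence $\Hom(Z_k,X_j[r])=0$ for all $r$ and all $j\ne k$. It follows that the derived equivalence takes each $X_j$, including $X_k$, to the simple module $S'_j$.

Each $X_j$ is fixed by $\psi$. So $X_j\otimes_A\bP$ goes to a perfect complex over $A'$ with cohomology $S'_j$ in degrees $0$ and $-3$ only. As $A'$ is self-injective, its minimal form lies in degrees $-3,\dots,0$. Thus $\Omega^4S'_j\simeq S'_j$, and $A'$ is a GQT algebra. Comparing Euler forms by means of~\eqref{e:class} gives $b'_{ij}=b([X_i],[X_j])$ for all $i,j$, where $b$ is extended bilinearly.

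Under the assumption on $k$, the module $X_j/S_j$ has length $d_ka_{kj}$ and top $S_k^{a_{kj}}$. This is clear if there is no loop at $k$. If there is a loop $\la$, it holds because the paths $\la^r\be$, with $r<d_k$ and $\be\colon k\to j$, are free. So $a'_{jk}=\dim\Hom(X_j,S_k)=a_{kj}$, and the rest of (a) follows from the formula for $b'$.

In (b) we have $X_i=S_i$ and $\Ext^1(S_i,X_j)\simeq\Ext^1(S_i,S_j)$, while $b'_{ij}=b_{ij}$. For (c), note that $d_k$ is determined by the extension closure of $S_k$ in the derived category. If $j$ and $k$ form no $2$-cycle, then $A/A(1-e_j)A$ is the quotient of $eAe$ by the idempotent $e-e_j$. The same is true for $A'$, and $eA'e=eAe$.
\end{proof}

\subsection{Loops}

\begin{lemma}\label{l:loop}
Let $\la$ be a loop at $k$.
\begin{enumerate}
\item If $k$ lies on no $2$-cycle, then $d_k=2$.
\item If $n\ge4$ and $k\rightleftarrows i$ is a $2$-cycle, then $k$ is a leaf and $i$ has no loop.
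\end{enumerate}
\end{lemma}
\begin{proof}
(a) Suppose $d_k\ge3$, so that $\la^2$ is free. If $\inn(k)\ge3$, three incoming arrows and the outgoing $\la$ form a free $\widetilde D_4$. It can be prolonged by an arrow ending at the target of $\la$, which is forbidden. By this, its dual and the balance, the other arrows at $k$ are just $x\to k\to y$, and $p_x=p_y$. Consider the free tree with center $k$ and arms
\[
k\leftarrow x,\qquad k\to k\leftarrow x,\qquad k\leftarrow k\to y .
\]
Another arrow starting at $x$, or an arrow $z\to x$ with $z\neq y$, would prolong the first two arms to a forbidden $Y(2,3,2)$. So $y\Rightarrow x$ by Lemma~\ref{l:num}(c). By Lemma~\ref{l:free}(b), the last two arms can then be prolonged indefinitely along the double arrow, which is forbidden.

(b) A loop at $i$ would give a $4$-cycle in the separated graph, forcing $n=2$. If $k$ is not a leaf, the balance gives arrows $x\to k\to y$ with $x,y\notin\{i,k\}$. The arrows at $k$ then form a $\widetilde D_5$ in the separated graph, which is a whole component. So $x=y$ would force $n=3$. Hence $x\ne y$, and $p_x=p_y$. By Lemmas~\ref{l:num}(c) and~\ref{l:free} there is a free path $z\to x\to k$, which prolongs the $\widetilde D_5$ to a forbidden tree.
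\end{proof}

\subsection{Two-cycles}

\begin{prop}\label{p:two}
Let $n\ge4$. Distinct $2$-cycles of $Q$ are disjoint, and each $2$-cycle $i\rightleftarrows j$ is of one of two kinds:
\begin{itemize}
\item a \emph{pendant}: one end is a leaf, and the other has no loop;
\item a \emph{digon}: neither end is a leaf or has a loop, and $b_{xi}=-b_{xj}$ for all $x$.
\end{itemize}
\end{prop}
\begin{proof}
Suppose that neither $i$ nor $j$ is a leaf. There are no loops at $i,j$ by Lemma~\ref{l:loop}, and no double arrows by the separated graph. Let $V_i^-$ and $V_i^+$ be the sets of sources of arrows to $i$ and of targets of arrows from $i$, omitting $j$. Define $V_j^\pm$ similarly. By the balance, all four sets are non-empty. No vertex lies in all four, since this would give a hexagon in the separated graph and force $n=3$. We claim that
\begin{equation}\label{e:digon}
V_i^-=V_j^+\quad\text{and}\quad V_j^-=V_i^+ .
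\end{equation}

\emph{Step 1. If $V_j^-=\{s\}$, $V_j^+=\{t\}$ and $\out(s)=1$, then some path $z\to s\to j$ is free.}
We have $p_s=p_t$ and $p_j=\sum_{z\to s}p_z$. If the assertion fails, Lemma~\ref{l:free} shows that $P_s^-$ is $P_t$, $P_i\oplus P_t$ or $P_i$. The first two cases contradict Lemma~\ref{l:num}(c), at $s$ and at $j$ respectively.

In the third case $p_i=p_j$, and we mutate at $s$. Then $b'_{ij}=1$. By Proposition~\ref{p:mut} and Lemma~\ref{l:free}(d), a single arrow $i\to j$ is the only arrow of $Q'$ ending at $j$. So $v'_i>v'_j$. But $v'_i$ is the Euler pairing of the tilting complex with $P_i$, which depends only on $p_i$. So $v'_i=v'_j$, a contradiction.

\emph{Step 2. If $x\in V_i^-\setminus V_j^+$, then $V_j^-$ and $V_j^+$ are singletons, $V_i^-\setminus V_j^+=\{x\}$, $\out(x)=1$ and $x\notin V_i^+$.}
Choose $s\in V_j^-$ and $t\in V_j^+$, and consider the free tree with center $i$ and arms
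\begin{equation}\label{e:tree}
i\leftarrow x,\qquad i\to j\leftarrow s,\qquad i\leftarrow j\to t .
\end{equation}
A second element of $V_j^-$ or $V_j^+$ would give a free tree properly containing $\widetilde D_5$. The second arm can now be prolonged at $s$, by another arrow starting at $s$ or by Step~1. Dually the third arm can be prolonged at $t$. We obtain a free $Y(1,3,3)$.

This tree would be enlarged by another arrow starting at $x$, or by another element of $V_i^-\setminus V_j^+$. Once $\out(x)=1$ is known, it would also be enlarged by an arrow $i\to x$ at the center. This proves Step~2.

\emph{Step 3. In the situation of Step 2 we have $t\in V_i^-$.}
Otherwise the dual of Step~2, with $i$ and $j$ exchanged, applies to $t$. So $V_i^-$ and $V_i^+$ are singletons. Step~1, applied at $i$, gives a free path $z\to x\to i$. It cannot prolong the first arm of our $Y(1,3,3)$, so $z\to x\to i\to j$ is not free. Hence $a_{jz}>0$. As $z\ne i$, we get $z=t$.

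We may now take $i\leftarrow j\to t\to x$ as the third arm. It cannot be prolonged, so $\inn(x)=1$. Dually $\out(t)=1$. Lemma~\ref{l:num}(c) gives $v_t>v_x>v_t$, a contradiction.

\emph{Step 4. Proof of~\eqref{e:digon}.}
If it fails, we may assume by symmetry that we are in the situation of Step~2. Then $V_i^-=\{x,t\}$. Moreover $s\in V_i^+$, for otherwise Step~2 with $i,j$ exchanged would make $V_i^-$ a singleton. In particular $s\neq t$. As $p_s=p_t$, the balance at $i$ shows that $V_i^+\ne\{s\}$. By the dual of Step~2, $V_i^+=\{y,s\}$ with $y\notin V_i^-$. Thus $t,s,x,y$ are distinct, and the non-zero pairs $(b_{zi},b_{zj})$ are
\[
(1,-1),\quad(-1,1),\quad(1,0),\quad(-1,0)\qquad\text{for }z=t,s,x,y .
\]
We conclude that, whether or not~\eqref{e:digon} holds, a $2$-cycle without a leaf always has a vertex $z$ with $b_{zi}b_{zj}\ne0$.

Now mutate the configuration just found at $j$. The $2$-cycle persists, and $(b'_{zi},b'_{zj})=(b_{zi}+b_{zj},-b_{zj})$. The four pairs become $(0,\pm1)$ and $(\pm1,0)$. This contradicts the preceding conclusion, applied to $A'$. So~\eqref{e:digon} holds, and the $2$-cycle is a digon.

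\emph{Step 5. Disjointness.}
A digon meets no other $2$-cycle, since no vertex lies in all four sets $V_i^\pm,V_j^\pm$. Suppose $k\rightleftarrows i\rightleftarrows m$ with $k,m$ leaves. As $n\ge4$, the balance gives an arrow $x\to i$ with $x\notin\{i,k,m\}$. Loops at both $k$ and $m$ would give a hexagon in the separated graph which is not a component. So we may assume that $m$ has no loop. The arrows from $x,k,m$ to $i$ and the arrow $i\to m$ then form a free $\widetilde D_4$. It is enlarged by the loop starting at $k$ if there is one, and by $i\to k$ otherwise. This is forbidden.
\end{proof}

\subsection{The exchange matrix}

Let $n\ge4$. By the balance, every leaf lies on a pendant. Let $\pi$ take each leaf to its neighbor and fix the other vertices. Put $\hat d_x=1$ if $x$ is a leaf and $\hat d_x=d_x$ otherwise. Then $\hat d_x\in\{1,2\}$ by Lemma~\ref{l:loop}.

\begin{dfn}
The \emph{exchange matrix} of $A$ is $\hB(A)=(b_{\pi x,\pi y}\,\hat d_y)$. Its mutation at $k$ is \emph{good} if $\mu_k\hB(A)=\hB(\mu_k^+(A))$.
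\end{dfn}

This matrix is skew-symmetrizable, and it is connected by Proposition~\ref{p:two}. The ends of a pendant have equal rows, and the ends of a digon have opposite rows.

\begin{prop}\label{p:good}
The mutation at any vertex $k$ which is not a leaf is good, and preserves $\hat d$. It preserves the set of leaves, with one exception: if $k\rightleftarrows j$ is a $2$-cycle, then $j$ is a leaf in exactly one of $Q$ and $Q'$.
\end{prop}
\begin{proof}
Proposition~\ref{p:mut} applies, by Lemma~\ref{l:loop}(b). Consider a vertex which is a leaf of $Q$ or $Q'$ and forms no $2$-cycle with $k$. It is not a neighbor of $k$, so its arrows do not change. Proposition~\ref{p:mut} now gives all the assertions, except those which concern a vertex $j$ with $k\rightleftarrows j$.

For such $j$ and for $x\ne j,k$, we have $b'_{xk}=-b_{xk}$ and $b'_{xj}=b_{xj}+b_{xk}$. If the $2$-cycle is a digon, then $b'_{xj}=0$. By Proposition~\ref{p:two} the vertex $j$ becomes a leaf, and $b'_{x,\pi'j}=-b_{xk}=b_{xj}$. If $j$ is a leaf, then $b'_{xj}=b_{xk}=b_{x,\pi j}$, and the $2$-cycle becomes a digon. In both cases $\hat d_j$ stays $1$ and the column of $j$ is unchanged. This agrees with matrix mutation, since the $(k,j)$ entry of $\hB(A)$ is zero.
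\end{proof}

An algebra is \emph{reachable} from $A$ if it is obtained by a sequence of mutations, each at a vertex which is not a leaf.

\begin{cor}\label{c:finite}
Up to relabeling, every matrix mutation equivalent to $\hB(A)$ is the exchange matrix of a reachable algebra. There are finitely many such matrices, and each has a null vector with positive entries.
\end{cor}
\begin{proof}
The matrix mutations at the two ends of a pendant differ by a transposition. This gives the first assertion. All entries have absolute value at most $4$, which gives the second. By the balance, the vector $(v_y/\hat d_y)$ is a null vector once its entries at both ends of each pendant are replaced by $v_{\pi y}/2$.
\end{proof}

\section{Mutations of the algebras of triangulations}\label{s:flips}

\subsection{Flips}

\begin{prop}\label{p:flip}
Suppose that $\gL=\gL(T,w)$ is a GQT algebra, and let $T'$ be the flip of $T$ at an arc $k$. Then $\gL'=\gL(T',w)$ is Morita equivalent to both the positive and the negative mutation of $\gL$ at $k$.
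\end{prop}
\begin{proof}
Reversing the orientation exchanges the two mutations, so we treat the positive one. Put $F=F(T,w)$, $F'=F(T',w)$ and $e=1-e_k$. We first construct a two-term complex $Z$ of projective $F$-modules, with differential $\partial$, and a homomorphism
\[
\Phi\colon F'\to\End(eF\oplus Z)
\]
to the endomorphism algebra in the homotopy category. Here $P_x=e_xF$, and the arrows not affected by the flip go to themselves.

\emph{Step 1. The arc $k$ is not pending.}
Its two triangles have arrows $\al_r\colon x_r\to k$, $\be_r\colon k\to y_r$ and $\ga_r\colon y_r\to x_r$. For $\{r,s\}=\{1,2\}$ their relations are
\[
\be_r\ga_r=\be_sD_r,\qquad \ga_s\al_s=D_r\al_r,\qquad \al_r\be_r=E_r,
\]
where $D_r$ and $E_r$ are scalar multiples of $g$-paths. The new triangles have arrows $\de_r\colon x_r\to y_s$, $\be^*_s\colon y_s\to k$ and $\al_r^*\colon k\to x_r$. In the cycles around the punctures, $\al_r\be_s$ is replaced by $\de_r$, and $\ga_r$ by $\be_r^*\al_r^*$. With these identifications the new relations are
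\[
\be_s^*\al_r^*=D_r,\qquad \de_r\be_s^*=E_r\be_r^*,\qquad \al_r^*\de_r=\al_s^*E_s .
\]
Let $\partial=(\be_1,-\be_2)\colon P_{y_1}\oplus P_{y_2}\to P_k$, and define $\Phi$ by
\[
\de_r=\al_r\be_s,\qquad \be_1^*=(1,0),\quad \be_2^*=(0,1),\qquad
\al_1^*=\binom{\ga_1}{D_1},\quad \al_2^*=\binom{D_2}{\ga_2}.
\]
Then $\be_r^*\al_r^*=\ga_r$, so the identifications are respected, and the first new relation is clear. The second holds because $\al_r\partial$ is null-homotopic. The third follows from $\al_1^*\al_1=\al_2^*\al_2$.

\emph{Step 2. The arc $k$ is pending.}
Let $\la$ be its loop, with scalar $h$, and let its triangle have arrows $\al\colon x\to k$, $\be\colon k\to y$ and $\ga\colon y\to x$. The relations can be written as
\[
\be\ga=\la\be D,\qquad \ga\al=D\al\la,\qquad \al\be=E,\qquad \la^2=\be G\al,\quad\text{where }G=D+h\ga .
\]
The flip replaces $\al\la\be$ by an arrow $\de$, and $\ga$ by a path $\be^*\la^*\al^*$. The new relations are
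\[
\al^*\de=\la^*\al^*E,\qquad \de\be^*=E\be^*\la^*,\qquad \be^*\al^*=D,\qquad (\la^*)^2=\al^*(E+h\de)\be^* .
\]
In $F$, with $\de=\al\la\be$, we have $\ga E=D\de$ and $E\ga=\de D$, hence $GED=DEG$. We also have $\ga\de=DEGE$. Let $\partial=(\la\be,-\be)\colon P_y^2\to P_k$, and put
\[
\be^*=(1,0),\qquad \al^*=\binom D\ga,\qquad
\la^*=\left(\begin{pmatrix}0&1\\GE&0\end{pmatrix},\,-\la\right).
\]
Then $\be^*\la^*\al^*=\ga$, and the first and third new relations follow from the identities above. The second holds because $\al\partial$ is null-homotopic. For the fourth, the homotopy $\binom0{-G\al}$ changes $(\la^*)^2$ into $\binom{GE}{G\de}\be^*=\al^*(E+h\de)\be^*$.

\emph{Step 3. The corner at $e$.}
Both $eFe$ and $eF'e$ are generated by the idempotents, the unaffected arrows and the elements $\ga_r,\de_r$, respectively $\ga,\de$. The map $\Phi$ matches these generators. Since $T$ is the flip of $T'$, there is also such a map in the other direction. So $\Phi\colon eF'e\to eFe$ is an isomorphism.

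Let $L_0\subset eFe$ be the ideal generated by these generators, omitting idempotents and split arrows. At most one triangle at $k$ is self-folded, so $L_0\subset L$. Conversely, $E$ lies in $L_0$, and so does $E_r$ unless its triangle is split. Hence a path in $eFe$ with many non-split arrows lies in a high power of $L_0$. So $L$ induces the $L_0$-adic topology on $eFe$, and the same holds for $F'$.

It follows that $e\gL'e\simeq e\gL e$ and that $\gL'$ is finite-dimensional. Moreover, with $Z$ now taken over $\gL$, the map $\Phi$ induces
\[
\Phi\colon\gL'\to A'=\End(e\gL\oplus Z).
\]
The map $\partial$ is a right $\add(e\gL)$-approximation, possibly not minimal, and $\gL/\gL e\gL$ is $K$ or $K[\la]/(\la^2)$. So $A'$ is Morita equivalent to the mutation at $k$, and is a GQT algebra.

\emph{Step 4. Surjectivity.}
The image of $\Phi$ contains the two projections from $Z$, hence $eA'e_k$. For $e_kA'e$ we use that the syzygies between the arrows starting at $k$ are generated by the relations starting at $k$. In Step~1, this says that $\al_1^*,\al_2^*$ generate $\ker\partial$.

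In Step~2, it says that $\binom{\be D}{\ga}$ and $\binom{\la}{G\al}$ generate the kernel of $(\la,-\be)$. Let $\la\be u=\be v$. After subtracting a multiple of $\al^*$ from $\binom uv$, we have $\be u=\la t$ and $v=G\al t$ for some $t$. Then $\binom tu=\binom{\be D}{\ga}s'+\binom{\la}{G\al}t'$, and so
\[
\binom uv=\la^*\al^*s'+\al^*(\al+h\al\la)t' .
\]
Thus the image contains $e_kA'e$ in both cases.

Finally, take an endomorphism of $Z$. After subtracting a linear combination of $1$ and, in Step~2, $\la^*$, its component on $P_k$ factors through $\partial$. Up to homotopy it then factors through $\add(e\gL)$. So $\Phi$ is surjective.

\emph{Step 5. Injectivity.}
Over $e\gL'e$, the space $e\gL'e_k$ is generated by $\be_1^*,\be_2^*$, respectively by $\be^*,\be^*\la^*$. These go to the two projections. The null-homotopic maps $Z\to e\gL$ are generated by the $\al_r\partial$, respectively by $\al\partial$ and $\al\la\partial=(EGE,-\de)$. The corresponding combinations already vanish in $\gL'$. For the last one this follows from
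\[
\de\be^*\la^*=E\be^*(\la^*)^2=ED(E+h\de)\be^*=EGE\be^* .
\]
So $\Phi$ is bijective on $e\gL'e_k$. As $A'$ is symmetric,
\[
\dim e_k\gL'e\ge\dim e_kA'e=\dim eA'e_k=\dim e\gL'e_k .
\]
Reversing the orientation gives the opposite inequality between the outer terms. Hence the kernel $N$ of $\Phi$ lies in $e_k\gL'e_k$.

By Proposition~\ref{p:mut}(c), $\Phi$ is an isomorphism modulo the ideals generated by $e$. Let $S$ be the simple module of this quotient. Then $\Ext^1(S,S)$ is the same over $\gL'$ and over $A'$. So the five-term sequence for a change of rings gives an exact sequence
\[
0\to\Hom_{A'}(S\otimes_{\gL'}N,S)\to\Ext^2_{A'}(S,S)\to\Ext^2_{\gL'}(S,S).
\]
In Step~1 the middle term vanishes, by~\eqref{e:seq}. In Step~2 it is one-dimensional, and the last map is injective. Indeed, the square of a non-zero class in $\Ext^1(S,S)$ is non-zero over $\gL'$, because no uniserial module of length three has only factors $S$. In both cases the first term vanishes. As all composition factors of $N$ on either side belong to $k$, this gives $N=0$.
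\end{proof}

\begin{cor}\label{c:exist}
If $w$ is non-singular, then $\gL(T,w)$ is a GQT algebra and is periodic of period four. If moreover $m_pn_p\ge3$ for all $p$, then $\gL(T,w)=W(T,w)$.
\end{cor}
\begin{proof}
If all $m_pn_p\ge3$, the relations~\eqref{e:rel} have independent quadratic parts. So $W(T,w)=\gL(T,w)$ by Theorem~\ref{t:ES}(a) and Lemma~\ref{l:num}(a). By Proposition~\ref{p:flip}, it suffices to prove the first assertion for one triangulation of each weighted orbifold. The standard triangulations cover all cases except $\cO_5$ with all $m_p=1$.

In that case take $T=T_5$. The quiver of $W(T,w)$ consists of a triangle $x\xrightarrow{\al}a\xrightarrow{\be}y\to x$, a loop $\la$ at $a$, and a cycle $x\to i\to y\to j\to x$. Eliminating the two other arrows from~\eqref{e:rel} leaves eight relations, no two of them parallel. Six contain a path of length two.

The other two contain $\al\la\be$, preceded by $j\to x$ or followed by $y\to j$. The path $\al\la\be$ is free, since it does not occur in the only minimal relation from $x$ to $y$. The other proper subpaths of these two paths are free by Lemma~\ref{l:free}(a). So none of the eight relations lies in $IJ+JI$, and again $W(T,w)=\gL(T,w)$.
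\end{proof}

\begin{lemma}\label{l:higher}
The higher tetrahedral algebra $\gL(m,\la)$, with $m\ge2$ and $\la\ne0$, is Morita equivalent to some $\gL(T,w)$ with $w$ non-singular.
\end{lemma}
\begin{proof}
Take the sphere with punctures $p,q_1,q_2,q_3$ of weights $m,1,1,1$. Let $T$ have three split triangles based at $p$. By Remark~\ref{r:split}, the basic algebra $A$ of $\gL(T,w)$ has the $2$-regular quiver of the tetrahedron.

Give the span of the punctures the orthogonal form with $\langle q,q\rangle=m_q$. For the tetrahedron, the Cartan matrix is the Gram matrix of the sums of the ends of the arcs~\cite{ES1}. By the shape of $Z$, this description is preserved by flips. Hence the Cartan matrix of $A$ is the Gram matrix of the six vectors $p\pm q_r$. It has no zero entry, and $\dim A=36m$. A weighted surface algebra with this quiver comes from a tetrahedron, whose opposite edges give a zero entry. Now apply Theorem~\ref{t:ES}(b) and (c).
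\end{proof}

\subsection{Exchanging a radius and its rim}

A radius cannot be flipped, so for split triangles we need one more move.

\begin{lemma}\label{l:swap}
Let $w$ be non-singular, and let $T$ have a split triangle with rim $\ell$. There is a non-singular weighting $w'$ and an isomorphism between the basic algebras of $\gL(T,w')$ and $\gL(T,w)$ which exchanges the two vertices of this triangle and fixes the others.
\end{lemma}
\begin{proof}
By Proposition~\ref{p:flip}, the statement is invariant under flips of the other arcs. So we may assume that every puncture other than the base point $p$ of $\ell$ lies inside a self-folded triangle based at $p$. Put $c=c_p$.

Call the arrows of the triangles which are not self-folded \emph{main arrows}, and let $M$ be the ideal they generate. Let $N$ be the number of main arrows in a cycle $\theta C_\theta$ at $p$. It is a positive multiple of $3$.

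For a pending arc or rim $z$, let $\eps_z$ be its loop, respectively the cycle $\sigma\tau$ of Remark~\ref{r:split}. Let $\eps_zX_z$ be the $g$-path of length $m_pn_p$. Then $X_z$ commutes with $\eps_z$, and $\eps_z^2\equiv s_z\eps_z$ modulo $M^N$. Here $s_z$ is the scalar of the inner puncture if $z$ is the rim of a split triangle, and $s_z=0$ otherwise.

Let the other triangle at $\ell$ have arrows $\al\colon x\to\ell$, $\be\colon\ell\to y$, $\ga\colon y\to x$ and relations
\[
\be\ga=\eps_\ell\be D,\qquad \ga\al=D\al\eps_\ell,\qquad \al\be=E .
\]
If $N=3$, each of $x,y$ is pending or a rim, $D=c\,\eps_y\ga\eps_x$ and $E=c\,\eps_x\al\eps_\ell\be\eps_y$. In this case put $\kappa=c\,s_xs_ys_\ell$. If $N>3$, put $\kappa=0$. Since $w$ is non-singular, $\kappa\ne1$.

We first show that $M^{N+1}=0$. The relations replace two consecutive arrows of a triangle by a $g$-path. If $N>3$, this raises the number of main arrows. If $N=3$, it inserts the missing $\eps_z$ between them. Together with~\eqref{e:fold}, this shows that $M^{N+1}$ is generated modulo $M^{N+2}$ by the $g$-paths
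\[
\omega=\theta C_\theta\theta=\theta f(\theta)C_{f(\theta)}=c\,C_{f^2(\theta)}C_{f(\theta)},\qquad\theta\text{ a main arrow}.
\]
If $N>3$, the last expression lies in $M^{2N-2}\subset M^{N+2}$. If $N=3$ and, say, $\theta=\al$, it is congruent to $c\,s_y\eps_x\omega\eps_\ell$. This is congruent to $\kappa\omega$, because $\omega=\eps_xX_x\al=\al X_\ell\eps_\ell$. In both cases $M^{N+1}=M^{N+2}$, so this ideal vanishes in the completion.

Now use the presentation of Remark~\ref{r:split} at the split triangles, and substitute
\[
\eps'_\ell=\eps_\ell-s_\ell e_\ell,\qquad \ga'=\ga-s_\ell D,\qquad s'_\ell=-s_\ell,\qquad c'=c/(1-\kappa).
\]
Then $\eps'_\ell/s'_\ell$ is the idempotent complementary to $\eps_\ell/s_\ell$. Also $\be\ga'=\eps'_\ell\be D$ and $\ga'\al=D\al\eps'_\ell$. It remains to see how the substitution affects $D$ and the right hand sides of the other relations.

If $N\ge6$, each of the paths affected has at least $N-2$ main arrows, and contains $\eps_\ell$ only within $\al\eps_\ell\be$. Each correction term raises the power of $M$ by at least $N-3$. Since $2N-5\ge N+1$, nothing changes.

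If $N=3$, then
\[
\eps_y\ga'\eps_x=(1-\kappa)\eps_y\ga\eps_x,\qquad
\eps_x\al\eps'_\ell\be\eps_y=(1-\kappa)\eps_x\al\eps_\ell\be\eps_y ,
\]
so $D'=D$ and $E'=E$. If $x$ is not the rim of a split triangle, then $\kappa=0$ and $X'_x=X_x(1-2cs_ys_\ell\eps_x)$. For pending $x$, this is compensated by adding $2cs_ys_\ell$ to its scalar $h$. For a rim $x$, the relations~\eqref{e:fold} are unaffected, since $X_x\eps_x\sigma$ and $\tau\eps_xX_x$ lie in $M^6=0$. The same applies to $y$.

So the new generators satisfy the relations for a weighting $w'$. It is non-singular, since $\kappa'=-\kappa/(1-\kappa)\ne1$. The same substitution for $w'$ gives the inverse homomorphism.
\end{proof}

\begin{cor}\label{c:closed}
The class of basic algebras of the $\gL(T,w)$ with $w$ non-singular is closed under positive and negative mutation at vertices which are not leaves.
\end{cor}
\begin{proof}
The radius of a non-split triangle is a leaf. For the radius of a split triangle, use Lemma~\ref{l:swap} to turn it into a rim. Then apply Proposition~\ref{p:flip}.
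\end{proof}

\section{Standard forms}\label{s:std}

In this section $A$ is a basic GQT algebra with $n\ge4$ vertices. We freely replace it by reachable algebras.

\subsection{The orbifold of an algebra}

\begin{prop}\label{p:orb}
There is a triangulation $T$ of a closed orbifold with $\hB(A)=\hB(T)$ and $\hat d=d^T$.
\end{prop}
\begin{proof}
By Corollary~\ref{c:finite}, Theorem~\ref{t:FST} applies. The weights in our diagrams are powers of two. As there is a positive null vector, there are no sinks or sources. So the only exceptional diagram which might occur is $X_7$.

In $X_7$, each vertex meets an arrow of weight one, and no two rows are equal or opposite. So $Q$ would be the quiver $X_7$ itself. Take the arrow $y_1\to c$ and the paths $c\to x_r\to y_r$ for $r=2,3$, which are free by Lemma~\ref{l:free}(b). Prolonging the last two along the double arrows gives a forbidden tree.

Hence the diagram comes from an orbifold. The diagram determines the matrix $\bigl(b^T_{xy}\sqrt{d^T_xd^T_y}\bigr)$. So $(b^T_{xy})$ has a positive null vector for every triangulation $T$.

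Suppose there is a boundary segment, with ends $p$ and $q$. The orbifold is not a disc or annulus without punctures and orbifold points, as these have triangulations with a sink. Since $n\ge4$, there is then an arc from $p$ to $q$: follow the segment with a detour around a puncture, an orbifold point, a handle or another boundary component. In a triangulation containing this arc, Lemma~\ref{l:kernel} gives both $\phi(p)+\phi(q)=0$ and $\phi(p)+\phi(q)>0$. So the orbifold is closed.

We may now assume that $\hB(A)$ has the diagram of a standard triangulation $T$. If $x$ and $y$ are adjacent, comparing weights shows that $\hat d_xd^T_x\hat d_yd^T_y$ is a square. By connectedness, either $\hat d=d^T$ and we are done, or $\hat d_xd^T_x=2$ for all $x$.

In the latter case $b^T_{xy}$ is even whenever $x$ and $y$ are not pending. So two non-pending sides of a triangle are also sides of a second one. As $n\ge4$, only two possibilities remain.

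In the first, $T$ is the annulus of two triangles bounded by two pending arcs. Then $\hB(A)$ and $\hat d$ are those of a triangle whose sides are two pending arcs and a rim.

In the second, $T$ consists of two triangles with two pending sides each. Then $Q$ consists of two triangles $c\to x_r\Rightarrow y_r\to c$ and a loop at $c$. The arrows at $c$ form a $\widetilde D_5$ in the separated graph. A free path $x_1\to y_1\to c$ prolongs it to a forbidden tree.
\end{proof}

\subsection{Reduction to $2$-regular quivers}

\begin{prop}\label{p:regular}
Either some reachable algebra has a $2$-regular quiver, or the orbifold is $\cO_5$ and no reachable algebra has a $2$-cycle.
\end{prop}
\begin{proof}
Suppose first that the orbifold is not $\cO_5$, and let $\hB(A)=\hB(T)$ with $T$ standard. If $Q$ has no leaf, it is obtained from $Q(T)$ by adding $2$-cycles. The separated graph of $Q(T)$ is a union of cycles, so nothing can be added, and $Q=Q(T)$. It therefore suffices to remove the leaves.

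A pendant gives two vertices $k,\ell$ with equal rows. So $Q(T)$ has arrows from two vertices $x,x'$ to both of $k,\ell$, and from both to two vertices $y,y'$. The four triangles at $k$ and $\ell$ give four arrows from $\{y,y'\}$ to $\{x,x'\}$. By $2$-regularity these twelve arrows form all of $Q(T)$. Thus the orbifold is a torus with two punctures or a sphere with four, without orbifold points.

For the torus, $T$ has three closed arcs at one puncture and three arcs joining the punctures. By Lemma~\ref{l:kernel}, no null vector is supported on exactly two arcs. So there is no pendant.

For the sphere the diagram is $1,2\to3,4\to5,6\to1,2$. We may assume that $4$ is a leaf and that all the leaves are among $2,4,6$. Mutate successively at $1,3,5,1$. The diagrams become
\[
\begin{array}{c|l}
\text{vertex}&\text{resulting diagram}\\\hline
1&3,4\to1\to5,6\to2\to3,4\\
3&1\to3,5,6\to2\to4\to1\quad\text{and}\quad2\to1\\
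5&1\to3,6\to2\to4,5\to1\\
1&3,6\to1,2\to4,5\to3,6 .
\end{array}
\]
We follow the leaves by Proposition~\ref{p:good}. At the start no two rows are opposite, so $1$ lies on no digon. After the first step, therefore, the leaves are among $4,6$. The second step turns $3\rightleftarrows4$ into a digon. At this point only $4$ has the row opposite to that of $5$. As $2$-cycles are disjoint, $5$ lies on no digon. So there is no leaf after the third step.

The digon $3\rightleftarrows4$ persists by Proposition~\ref{p:mut}(b). Now $1$ could only form a digon with $2$. This would give a $\widetilde D_5$ in the separated graph which contains $3^+$ but not the edge of $3\to4$. So the last step creates no leaf, and it returns to the diagram of the tetrahedron.

Finally let the orbifold be $\cO_5$, and suppose that a reachable algebra has a $2$-cycle. After at most one mutation it is a pendant. The triangle on the pending arc has as its other sides either two rims or the sides of a once-punctured digon. This gives four triangulations. In each, two non-pending arcs have equal rows only if they form a self-folded triangle. So we may label the pendant as a self-folded triangle whose radius is the leaf. Flip the other rim, if there is one, and then the rim of this triangle. We reach $T_5$ with a digon at its puncture of valency two, that is, $Q=Q(T_5)$.
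\end{proof}

\subsection{The remaining standard form}

\begin{prop}\label{p:five}
Suppose that the orbifold is $\cO_5$ and no reachable algebra has a $2$-cycle. Then some reachable algebra is Morita equivalent to an algebra $\gL(T,w)$ with all $m_p=1$.
\end{prop}
\begin{proof}
Let $T$ be the triangulation with a pending arc and a rim based at different punctures. We may assume that $Q$ has a loop $\la$ at a vertex $a$, and further arrows
\[
\ga_1,\ga_2\colon y\to x,\qquad x\xrightarrow{\al}a\xrightarrow{\be}y,\qquad x\xrightarrow{\al_r}r\xrightarrow{\be_r}y\quad(r=1,2).
\]
Let $\Gamma$ be the ideal generated by $\ga_1,\ga_2$, and put $H=A/\Gamma$. Then $\la^2\in\Gamma$, and $e_aHe_y$ has basis $\be,\la\be$.

\emph{Step 1. The relations ending at $x$.}
By~\eqref{e:seq} at $r$, there is $u_r\in e_yAe_x$ such that $\be_ru_r$ is the minimal relation starting at $r$, and $u_r\al_r=0$ for a suitable choice of $\al_r$.

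In the mutation at $1$ followed by that at $2$, the new summands are the complexes $P_y\to P_r$. The simple modules at $x$ and $y$ correspond to $S_x$ and to the module $X$ of length three with socle $S_y$ and top $S_1\oplus S_2$. Suppose that a non-zero linear form on $e_y(\Gamma/\Gamma^2)e_x$ vanishes on $u_1,u_2$. It defines a non-zero element of $\Ext^1(X,S_x)$, hence an arrow $y\to x$ in the new quiver. The new value of $b_{yx}$ is zero, so there would be a $2$-cycle. We may therefore take $\ga_r=u_r$.

Write the minimal relation from $a$ to $x$ as $\nu_1\ga_1+\nu_2\ga_2$, with $\nu_r\in e_aAe_y$. The same argument, for the mutation at $a$ and the module $X_y$ of Proposition~\ref{p:mut}, shows that $\nu_1,\nu_2$ are independent in $e_aHe_y$.

Both have a non-zero coefficient at $\be$. If, say, $\nu_2$ does not, then $\be\ga_2$ and $\be_1\ga_2$ are free. The arms $y\leftarrow1$ and $y\leftarrow a\to a\leftarrow x$, together with a long zigzag starting with $\ga_2$, then form a forbidden tree.

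\emph{Step 2. We have $\Gamma^2=0$.}
By~\eqref{e:seq} at $x$, we can choose the arrows starting at $x$ anew so that $\al_r\be_r=-\al\nu_r$. We still have $\ga_r\al_r\in\Gamma^2$. The space $U=e_xHe_y$ is spanned by $\al_1\be_1,\al_2\be_2$, and equals $\al K[\la]\nu_r$ for either $r$. So $U\ga_1=U\ga_2$ modulo $\Gamma^2$. Modulo $\Gamma^3$ we have $\ga_2U\ga_1=0=\ga_1U\ga_2$, because $\be_r\ga_r=0$ and $\ga_r\al_r\in\Gamma^2$. Thus $\Gamma^2=\Gamma^3$, and $\Gamma^2=0$.

A symmetrizing form $t$ now embeds $e_i\Gamma e_j$ into the dual of $e_jHe_i$. In particular $e_a\Gamma e_y=e_x\Gamma e_a=e_x\Gamma e_y=0$, and $\dim e_a\Gamma e_a\le2$.

\emph{Step 3. Normalization.}
Take $\be=\nu_1$, rescale $\ga_2$ and $\la$ so that $\nu_2=(1-\la)\be$, and put $\ga=\ga_1+\ga_2$. After rescaling the $\al_r$ we have
\begin{equation}\label{e:five}
\begin{gathered}
\be_r\ga_r=0=\ga_r\al_r,\qquad \al\be=\al_1\be_1,\qquad \al_1\be_1+\al_2\be_2=\al\la\be,\\
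\be\ga=\la\be\ga_2,\qquad \ga\al=\ga_2\al\la .
\end{gathered}
\end{equation}
The last relation follows from the preceding one, since for all $j\geq0$
\[
t\bigl((\ga\al-\ga_2\al\la)\la^j\be\bigr)=t\bigl(\al\la^j(\be\ga-\la\be\ga_2)\bigr)=0 .
\]
Put $C=\be\ga_2\al$. Since $\ga_2\al\nu_2=0$, and $\ga_2$ pairs non-trivially with $e_xAe_y$, we have $t(C)=t(C\la)\ne0$. So $C,C\la$ is a basis of $e_a\Gamma e_a$, and
\begin{equation}\label{e:sq}
\la^2=C(c+h\la)\qquad\text{for some }c,h\in K .
\end{equation}
The nine relations \eqref{e:five} and \eqref{e:sq} have independent quadratic parts. By Lemma~\ref{l:num}(a) they define $A$.

Apply~\eqref{e:seq} at $a$ to these relations. It gives new arrows $\tilde\al\colon x\to a$ and $\tilde\la\colon a\to a$ with $\be\ga_2\tilde\al=\la\tilde\la$. Hence $t(\la^2\tilde\la)=t(\la\be\ga_2\tilde\al)$ is a non-zero multiple of $t(C\la)$. If $c=0$, then $\la^2\tilde\la=hC\la\tilde\la\in\Gamma^2=0$. So $c\ne0$, and rescaling the arrows starting at $x$ makes $c=1$.

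The nine relations are now those of $\gL(T,w)$ in the form of Remark~\ref{r:split}, with all $m_p=c_p=1$ and $\eps=e_1$. The two triangles are $(\al,\be,\ga)$ and $(\al_1+\al_2,\be_1+\be_2,\ga_2)$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:main}}

The last assertion and the implication (c)$\Rightarrow$(b) are Corollary~\ref{c:exist}, and (b)$\Rightarrow$(a) is clear.

Assume (a), with $A$ basic. If a reachable algebra has a $2$-regular quiver, it satisfies (c) by Theorem~\ref{t:ES}(b), Corollary~\ref{c:exist} and Lemma~\ref{l:higher}. Otherwise a reachable algebra satisfies (c) by Propositions~\ref{p:regular} and~\ref{p:five}. A mutation preserves the neighbors of the mutated vertex. So $A$ is recovered from this algebra by negative mutations at vertices which are not leaves. By Corollary~\ref{c:closed}, $A$ satisfies (c). \qed

\appendix

\section{Cartan matrices with at most three simple modules}

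\begin{proof}[Proof of Theorem~\ref{t:small}]
Suppose first that $(b_{ij})\ne0$. By the balance $n=3$, and the positive entries form an oriented triangle. By Lemma~\ref{l:free}(d) there are no $2$-cycles. If all arrows are simple, then $p_1=p_2=p_3$. Lemma~\ref{l:num}(c) then forces a loop at each vertex, so $Q$ is $2$-regular.

Otherwise let $y\Rightarrow x$, and mutate at the third vertex $k$. The result is again an oriented triangle, so $b'_{xy}=d_ka_{xk}a_{ky}-2>0$. We have $d_k\le2$, and a double arrow at $k$ excludes a loop. Hence all three arrows are double, and $Q$ is $2$-regular.

Suppose now that $(b_{ij})=0$. Let $P,P'$ be projective modules without a common summand, not both zero. We claim that there are only finitely many maps $P'\to P$ up to isomorphism. Otherwise their cokernels have infinitely many indecomposable summands, all of bounded dimension. Over a tame algebra, all but finitely many indecomposable modules of each dimension are fixed by the Auslander--Reiten translation \cite[Theorem~D]{CB}, which here is $\Omega^2$. So one of these summands satisfies $\Omega^2X\simeq X$.

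In the minimal presentation $R'\to R$ of $X$, the terms are summands of $P'$ and $P$, so $[R]\ne[R']$. But $2([R]-[R'])=[X\otimes_A\bP]=0$ by~\eqref{e:class}. This proves the claim.

Hence some $\varphi\in\Hom(P',P)$ has a dense orbit under the automorphisms of $P'$ and $P$. Its stabilizer is open in the kernel of the map
\[
\End(P')\oplus\End(P)\to\Hom(P',P),\qquad (u',u)\mapsto u\varphi-\varphi u' .
\]
Counting dimensions shows that this map is surjective. So the complex $Z=(P'\xrightarrow{\varphi}P)$ satisfies $\Hom(Z,Z[1])=0$. As $A$ is symmetric, also $\Hom(Z,Z[-1])=0$. The value of the Cartan form on $[P]-[P']$ is therefore $\dim\End(Z)>0$. So the Cartan matrix is positive definite.

The last assertion of the theorem follows from the definition of quaternion type and from Theorem~\ref{t:ES}(b).
\end{proof}

\end{document}
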